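\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cX}{\mathcal X}\newcommand{\cC}{\mathcal C}
\newcommand{\bH}{\mathbf H}\newcommand{\fm}{\mathfrak m}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\ram}{ram}\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\corank}{corank}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}

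\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Hasse principle for quadratic twists of a generic genus one quartic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an integral quartic with Galois group $S_4$ whose discriminant has a simple odd prime factor. Consider the square-free integers $d$ for which
$$C_d:dy^2=f(x)$$
is everywhere locally soluble. We show that $C_d$ survives all descents for $0\%$ of such $d$ with root number $+1$, and for exactly $50\%$ of those with root number $-1$. Combined with the rank one $2$-converse announced by OpenAI, this gives a genus one analogue of Stevenhagen's conjecture on the negative Pell equation: if $f$ has a real root, then exactly $25\%$ of the locally soluble twists have a rational point.
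\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent Bartel and Morgan \cite{BM} recently gave a conditional lower bound for the proportion of locally soluble quadratic twists of a genus one quartic which have a rational point, for certain quartics with Galois group in the Klein four-group. Here we treat a generic quartic, and find the exact proportion of the twists which survive all descents. By a $2$-converse theorem, it is also the proportion with a rational point.

\subsubsection{Locally soluble twists}
Let $f\in\Z[x]$ be a quartic such that
\begin{equation}\label{hyp}
\text{the Galois group of $f$ is $S_4$, and some odd prime divides $\disc f$ exactly once.}
\end{equation}
This holds for $100\%$ of integral quartics ordered by height, and for instance for $x^4-x-1$.

For a square-free integer $d$, let $C_d$ be the smooth projective curve with affine equation $dy^2=f(x)$. Its Jacobian $E_d$ is a quadratic twist of $E=E_1$. Let $\cD$ be the set of $d$ for which $C_d$ has points over every completion of $\Q$, and $\cD^{\pm}$ the subset on which $E_d$ has root number $\pm1$. These sets are thin: if non-empty, they have $\asymp X(\log X)^{-3/8}$ elements with $|d|\le X$. Percentages below are natural densities relative to the set in question, assumed non-empty.

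For $d\in\cD$, the curve $C_d$ has a class $[C_d]\in\Sha(E_d)[2]$, which vanishes precisely when $C_d(\Q)\neq\emptyset$. We say that $C_d$ \emph{survives all descents} if $[C_d]$ lies in the maximal divisible subgroup of $\Sha(E_d)$.

\begin{thm}\label{ThmA}
Suppose that $f$ satisfies \eqref{hyp}.
\begin{itemize}
\item[(1)] For $100\%$ of $d\in\cD^+$, the group $\Sel_{2^\infty}(E_d)$ is finite and $C_d(\Q)=\emptyset$.
\item[(2)] For $100\%$ of $d\in\cD^-$, the group $\Sel_{2^\infty}(E_d)$ has corank one. The curve $C_d$ survives all descents for exactly $50\%$ of $d\in\cD^-$.
\item[(3)] If $f$ has a real root, then $\cD^+$ and $\cD^-$ each make up $50\%$ of $\cD$.
\end{itemize}
\end{thm}
The theorem is unconditional. In the situation of (3), it shows that at least $75\%$ of the locally soluble twists violate the Hasse principle. We also determine the outcome of each individual $2^k$-descent (cf.~Theorem \ref{dist}).

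\subsubsection{Rational points}
The rank one $2$-converse for an elliptic curve $E'$ over $\Q$ includes the implication
\begin{equation}\label{cv}
\corank_{\Z_2}\Sel_{2^\infty}(E')=1\implies \#\Sha(E')<\infty .
\end{equation}
It is a theorem of the preprint \cite{OA}, for every $E'$. The next result is the only one in which we use it.

\begin{thm}\label{ThmB}
Suppose that $f$ satisfies \eqref{hyp}, and grant \eqref{cv} for the curves $E_d$. Then $C_d(\Q)\ne\emptyset$ for exactly $50\%$ of $d\in\cD^-$. If $f$ has a real root, then
$$
\lim_{X\to\infty}\frac{\#\{d\in\cD:|d|\le X,\ C_d(\Q)\neq\emptyset\}}{\#\{d\in\cD:|d|\le X\}}=\frac14 .
$$
\end{thm}

The corresponding density for the negative Pell equation was conjectured by Stevenhagen \cite{Ste} and established by Koymans and Pagano \cite{KP}. Smith \cite{Sm} determined the distribution of $2^\infty$-Selmer groups in full quadratic twist families. His results do not apply to the family $\cD$, which has density zero and along which the $2$-Selmer groups share a non-zero element. When the Jacobian has full rational $2$-torsion, Bartel and Morgan \cite{BM} found the distribution of $2$-Selmer ranks in such families. Under further hypotheses, including finiteness of $\Sha[2^\infty]$ in corank one, they deduced that at least $41\%$ of the odd twists in suitable local classes have a rational point. These are the twists settled by the first descent. An exact proportion requires all the higher descents.

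\subsubsection{About the proofs}
The curves $C_d$ are $2$-coverings attached to a single class $\zeta\in H^1(\Q,E[2])$. Using auxiliary primes as in Mazur--Rubin \cite{MR1}, we describe $\Sel_{2^k}(E_d)$ as the kernel of a skew-symmetric matrix $M(d)$, whose first row corresponds to $\zeta$. Theorem \ref{ThmA} follows from the equidistribution of $M(d)/2$.

The idea of comparing twists at the vertices of a cube, and of varying their prime factors in short intervals, is due to Smith \cite{Sm}. We only take cubes in the direction of primes at which $E[2]$ has no cohomology. The matrices at the vertices are then specialisations of one matrix over a group ring, so that their alternating sum is controlled by a $2$-descent over a multiquadratic field. For such congruences in group rings in the context of zeta elements, see \cite{OA} and \cite[\S2]{BT}.

This $2$-descent is governed by residue symbols between pairs of prime factors of $d$. The symbols between large primes whose Frobenius is a transposition form a uniformly random alternating matrix, and these primes are numerous enough that the remaining symbols may be frozen. The row of $\zeta$ needs separate care, because $\zeta$ is trivial at all the varying primes. We show that its first order deformation is not.

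\subsubsection{Organisation}
The matrices $M(d)$ are constructed in Section \ref{s:mat}. Section \ref{s:sym} contains the analytic estimates for residue symbols. Section \ref{s:pf} establishes the distribution of Selmer groups in \S\ref{ss:dist}, and applies it to the Hasse principle in \S\ref{ss:hp}.

\section{Selmer matrices}\label{s:mat}
The aim of this section is the congruence in Proposition \ref{mat}.

\subsubsection{Notation}
We identify $E_d[2^k]$ with $E[2^k]\otimes\chi_d$, where $\chi_d$ is the character of $\Q(\sqrt d)$. Put $V=E[2]=E_d[2]$. Each place $v$ comes with an embedding $\overline\Q\hookrightarrow\overline\Q_v$. We write $\loc_v$ for localisation and $\langle\ ,\ \rangle_v$ for the local Tate pairing, which is symmetric. \emph{Reciprocity} means that the sum of these pairings vanishes on global classes.

\subsection{The class of the quartic}
The roots of $f$ form a torsor under $V$. Let $\zeta\in H^1(\Q,V)$ be its class and $\Omega$ the splitting field of $f$. Then $C_d$ is the $2$-covering of $E_d$ attached to $\zeta$, and $\Gal(\Omega/\Q)=V\rtimes\GL(V)$. The module $V$ is absolutely simple and $H^1(\GL(V),V)=0$. By inflation and restriction,
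\begin{equation}\label{S4}
H^1(\Gamma,V)=\{0,\zeta\}\quad\text{for any central extension $\Gamma$ of $\Gal(\Omega/\Q)$.}
\end{equation}

Let $S$ be a finite set of places containing $2$, $\infty$ and the primes dividing the discriminant or the leading coefficient of $f$. A non-zero class in $H^1(\Q,V)$ remains non-zero over $\Q(V)$, and so is non-zero at infinitely many primes. After enlarging $S$, we may thus assume that
\begin{equation}\label{strict}
\text{a class in $H^1(\Q,V)$ unramified outside $S$ and trivial on $S$ is zero.}
\end{equation}

\subsubsection{Local conditions}
Let $\cK_{d,v}\subset H^1(\Q_v,V)$ be the Kummer image of $E_d(\Q_v)$. Let $p\notin S$. Then $\dim H^1(\Q_p,V)=2i(p)$, where $i(p)=\dim V^{\Frob_p}$. If $p\nmid d$, then $\cK_{d,p}$ is the unramified subgroup; if $p\mid d$, it meets the unramified subgroup trivially \cite[\S2]{MR2}. Hence $C_d(\Q_p)\ne\emptyset$ if and only if $p\nmid d$ or $\loc_p\zeta=0$.

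The primes $p\notin S$ with $\loc_p\zeta=0$ form a set $P=P_0\cup P_1\cup P_2$, where $i(p)=i$ on $P_i$. The Frobenius in $S_4$ is respectively a $3$-cycle, a transposition or the identity, so the densities are $1/3$, $1/4$ and $1/24$. Note that at a prime of $P_0$, any finite module with all composition factors $V$ has vanishing local cohomology.

Each $H^1(\Q_v,V)$ carries a quadratic form refining the Tate pairing, and the sum of these forms vanishes on global classes \cite[\S4]{PR}. The form vanishes on $\cK_{d,v}$ for every $d$ \cite[\S5]{KMR}. For $b\in P_1$, it follows that $H^1(\Q_b,V)$ is a hyperbolic plane. Its two isotropic lines are the unramified line $\F_2u_b$, and a line $\F_2t_b$ which equals $\cK_{d,b}$ whenever $b\mid d$. We write
\begin{equation}\label{coord}
\loc_b y=\fr_b(y)\,u_b+\ram_b(y)\,t_b .
\end{equation}
The quadratic form is $\fr_b\cdot\ram_b$, and the Kummer condition at $b\mid d$ is $\fr_b=0$.

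\begin{lem}\label{vis}
Let $F$ be the compositum of $\Q(E[2^k])$ and an abelian extension of $\Q$. A class in $H^1(\Q,V)$ which vanishes over $F$ is unramified outside $S$, and is different from $\zeta$.
\end{lem}
\begin{proof}
Since $\Gal(F/\Q(E[2^k]))$ is central in $\Gal(F/\Q)$, it has no non-zero equivariant homomorphism to $V$. So the class vanishes over $\Q(E[2^k])$, which gives the first assertion.

Suppose that the class is $\zeta$. Then the image $\Gamma\subset\GL_2(\Z_2)$ of the $2$-adic representation of $E$ surjects onto $\Gal(\Omega/\Q)$. Let $p$ be an odd prime dividing $\disc f$ exactly once. Inertia at $p$ acts on the roots of $f$ through a transposition. The curve $E$ has an integral model of discriminant $16\disc f$, so it has reduction type $I_1$ at $p$, and inertia maps onto a conjugate of $\left(\begin{smallmatrix}1&\Z_2\\0&1\end{smallmatrix}\right)$. Conjugate it by an element acting on $V$ with order three. In a suitable basis, the two inertia groups are the upper and lower unipotent groups, and so generate $\SL_2(\Z_2)$. Its image in $S_4$ is then a normal subgroup generated by two transpositions, which is impossible.
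\end{proof}

\subsection{Interpolation along a cube}
\subsubsection{Frames}
Let $d\in\cD$, $k\ge1$ and $r=\dim\Sel_2(E_d)$. Let $\Sigma$ be a set of $n$ primes outside $S$ which split completely in $\Q(E[2^k],\mu_{2^{k+1}},\sqrt d)$, each with a chosen Frobenius element. Then
$$
H=\bigoplus_{\ell\in\Sigma}H^1(\Q_\ell,E_d[2^k])=\bigoplus_{\ell\in\Sigma}\Hom(G_{\Q_\ell},E[2^k])=U\oplus U^*,
$$
where $U$ consists of the unramified classes and $U^*$ of those vanishing on the Frobenius elements. Both are free of rank $2n$ over $\Z/2^k$. Both are isotropic, as $-1$ is a $2^k$-th power in each $\Q_\ell$, and they are dual to each other.

A \emph{frame} for $d$ is a basis $e_1,\dots,e_{2n}$ of $U$ such that $\loc_\Sigma$ maps $\Sel_2(E_d)$ isomorphically onto the span of $e_1,\dots,e_r$ in $U/2U$, and sends $\zeta$ to $e_1$. Frames exist if and only if $\loc_\Sigma$ is injective on $\Sel_2(E_d)$. Given a frame, let $c_1=\zeta,c_2,\dots,c_r$ be the corresponding basis of $\Sel_2(E_d)$, let $e_i^*$ be the dual basis of $U^*$, and put
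$$
H'=\langle e_1^*,\dots,e_r^*,e_{r+1},\dots,e_{2n}\rangle .
$$
This direct summand of $H$ is its own orthogonal complement.

\subsubsection{Cubes}
Let $j\geq0$. Take distinct primes $q_1,q_1',\dots,q_j,q_j'\in P_0$ with $q_i\mid d$ and $q_i'\nmid d$. Suppose that
$$
L=\Q\Big(\sqrt{q_1q_1'},\dots,\sqrt{q_jq_j'}\Big)
$$
is completely split at $S$, at $\Sigma$, and at the prime factors of $d$ in $P_1\cup P_2$. For $I\subset\{1,\dots,j\}$, let $d_I$ be obtained from $d$ by replacing $q_i$ with $q_i'$ for $i\in I$.

Let $g_1,\dots,g_j$ be the basis of $G=\Gal(L/\Q)$ dual to the square roots above, and put $\Lambda=(\Z/2^k)[G]$. For $x\in\Lambda$, let $\tp(x)$ be the coefficient of $g_1\cdots g_j$. By Shapiro's lemma, $H^1(L,E_d[2^k])=H^1(\Q,E_d[2^k]\otimes\Lambda)$, and localisation at $\Sigma$ takes values in $H\otimes\Lambda$. Let $\Sel^\Sigma(L)$ be the module of classes satisfying the Kummer conditions outside $\Sigma$.

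Finally, let $J_m(d)$ be the image of $\Sel_{2^m}(E_d)\to\Sel_2(E_d)$. For an $r\times r$ matrix $M$ over $\Z_2$ or $\Z/2^k$ with $k\ge m$, put
$$
J_m(M)=\{x\bmod2: x\in\Z_2^r,\ xM\equiv0\bmod 2^m\}\subset\F_2^r .
$$

\begin{prop}\label{mat}
Fix a frame for $d$.
\begin{itemize}
\item[(1)] The map $\Sel^\Sigma(L)\to(H/H')\otimes\Lambda$ is bijective. In particular, for $i\le r$ there is a unique $y_i\in\Sel^\Sigma(L)$ of the form
$$
\loc_\Sigma y_i=e_i+\sum_{l\le r}M^L_{il}\,e_l^*+\sum_{l>r}N_{il}\,e_l,\qquad M^L_{il},N_{il}\in\Lambda .
$$
\item[(2)] The matrix $M(d)=M^{\Q}$ is skew-symmetric and divisible by $2$. In the basis $c_1,\dots,c_r$, we have $J_m(d)=J_m(M(d))$ for $m\le k$.
\item[(3)] The frame is also a frame for each $d_I$, and
$$
\sum_I(-1)^{|I|}M(d_I)=2^j\tp(M^L).
$$
\end{itemize}
\end{prop}
\begin{proof}
(1) The kernel is a Selmer group with self-dual local conditions. By Poitou--Tate duality, it suffices to show that it vanishes. If not, it contains a non-zero $G$-invariant element of order two. Since $E_d(L)[2]=0$, this element comes from some $c\in H^1(\Q,V)$.

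At the places outside $\Sigma$ which split in $L$, the class $c$ satisfies the Kummer condition, since it dies in $H^1(\Q_v,E_d)$. At the primes of $P_0$ there is no condition, and at the remaining primes outside $\Sigma$ it is unramified. Moreover $\loc_\Sigma c\in H'/2H'$, as $H'$ is a direct summand. Reciprocity with $c_1,\dots,c_r$ shows that $\loc_\Sigma c$ has no component along $e_1^*,\dots,e_r^*$. So $c\in\Sel_2(E_d)$, and $\loc_\Sigma c$ lies in the span of $e_{r+1},\dots,e_{2n}$. Hence $c=0$, a contradiction.

(2) Reciprocity for $y_i$ and $y_l$ reads $M_{il}+M_{li}=0$. By uniqueness, the construction is compatible with reduction modulo $2^m$, and $y_i$ reduces to $c_i$ modulo $2$. So $M(d)$ is divisible by $2$. A combination $\sum x_iy_i$ is unramified at $\Sigma$ exactly when $xM(d)=0$, and by (1) every Selmer class is such a combination.

(3) The local conditions $\cK_{d_I,v}$ do not depend on $I$, so neither does $\Sel_2(E_{d_I})$. Let $\chi_I$ be the character of $G$ attached to $\prod_{i\in I}q_iq_i'$. It defines a map $E_d[2^k]\otimes\Lambda\to E_{d_I}[2^k]$. This respects the Kummer conditions, as one checks at the three kinds of places in (1). By uniqueness, $M(d_I)=\chi_I(M^L)$. Finally, $\sum_I(-1)^{|I|}\chi_I=2^j\tp$ by orthogonality of characters.
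\end{proof}

\section{Residue symbols}\label{s:sym}
The output of this section is Propositions \ref{indep} and \ref{nd}.

\subsection{Boxes}
\subsubsection{Local classes}
Let $\xi\in\prod_{v\in S}\Q_v^\times/(\Q_v^\times)^2$ be a class whose twists are soluble at all $v\in S$, and $\cD_\xi$ the set of $d\in\cD$ in this class. Its elements are the integers $d_\xi m$, where $d_\xi$ is a fixed signed product of primes in $S$, and $m$ is a product of distinct primes in $P$ with prescribed square classes at the primes of $S$.

Put $\Omega_S=\Omega(\sqrt{-1},\sqrt p:p\in S)$. The Frobenius classes of $P$ generate $\Gal(\Omega_S/\Q)$, so no non-trivial quadratic character unramified outside $S$ is trivial on $P$. The Selberg--Delange method for Frobenian sets (cf.~\cite[\S2]{Se}) therefore gives
\begin{equation}\label{count}
\#\{d\in\cD_\xi:|d|\le X\}\sim\frac{c\,X}{|d_\xi|(\log X)^{3/8}},
\end{equation}
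with $c>0$ independent of $\xi$.

\subsubsection{Typical boxes}
Fix $\xi$ and $k\geq2$. Fix a constant $C_0$, large in terms of $k$ and $f$, and a constant $B>1$. Put
$$
\cL=\log\log X,\qquad\eta=(\log X)^{-3},\qquad y_0=(\log X)^{C_0}.
$$
Cut $(y_0,\infty)$ into consecutive intervals $(y,(1+\eta)y]$. Let $y_1$ and $y_2$ be the first endpoints exceeding $y_0^B$ and $\exp((\log X)^{1/100})$ respectively.

A \emph{cell at $y$} is the set of primes in one such interval with a given Frobenius class in $\Omega_S$. A \emph{box} is a set $\{a\,p_1\cdots p_s:p_i\in\cX_i\}$, where $a$ is square-free with all prime factors at most $y_0$, and the $\cX_i$ are cells in distinct intervals. Let $T$ be the set of prime factors of $d$ which lie in $P_1$ and exceed $y_2$. Within a box, we index $T$ by the corresponding cells. A box is \emph{typical} if it is contained in $\cD_\xi\cap[-X,X]$ and:
\begin{itemize}
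\item[(B1)] its elements have at most $\cL$ prime factors, and its cell at any $y$ has at least $\eta^2y$ elements;
\item[(B2)] at least $k$ of its cells consist of primes in $P_0$ up to $y_1$;
\item[(B3)] $|T|\ge0.24\,\cL$ and $\sum_{p\mid d,\ p\notin S\cup T}i(p)\le0.11\,\cL$.
\end{itemize}

\begin{lem}\label{box}
The typical boxes are disjoint. They cover $\cD_\xi\cap[-X,X]$ apart from a proportion $O(B^{-1/6})+o(1)$.
\end{lem}
\begin{proof}
Distinct boxes are disjoint. There are $O(\eta X\log X)$ integers up to $X$ which have two prime factors in one interval, or a prime factor in a cell violating (B1), or which exceed $X(1+\eta)^{-\cL}$. This is negligible by \eqref{count}.

For the other conditions we use the bound
$$
\sum_{m\le X}g(m)\ll\frac X{\log X}\prod_{p\le X}\Big(1+\frac{g(p)}p\Big),
$$
valid for multiplicative $g$ supported on square-free integers with $0\le g(p)\le4$ \cite{HR}. Let $h$ be additive with $0\le h(p)\le2$, and $0<z\le2$. By \eqref{count}, the mean of $z^{h(m)}$ over our set is $\ll\exp\big(\sum_{p\in P,\,p\le X}(z^{h(p)}-1)/p\big)$. The sums $\sum_{p\in P,\,p\le X}h(p)/p$ for the three counting functions in (B1) and (B3) are asymptotic to
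$$
\tfrac58\cL,\qquad\tfrac{99}{400}\cL,\qquad\big(\tfrac1{12}+\tfrac1{400}\big)\cL .
$$
Taking $z$ close to $1$ shows that these conditions fail for a proportion $o(1)$. For (B2) the sum is $\frac13\log B+o(1)$, and we take $z=1/2$.
\end{proof}

From now on $d$ is uniformly distributed in a typical box. The terms $o(1)$ are as $X\to\infty$, uniformly in the box and in the field $L$ below. An event holds \emph{with high probability} if its probability is $1-o(1)$.

\subsubsection{Auxiliary data}\label{sss:aux}
Let $F_X=\Q(E[2^k],\mu_{2^{k+1}},\sqrt p:p\le X)$. Let $\cC\subset H^1(\Q,V)$ be the finite group of classes unramified at all primes exceeding $X$, and $\cC_0$ the subgroup vanishing over $F_X$. By Lemma \ref{vis}, the order of $\cC_0$ is bounded and $\zeta\notin\cC_0$.

The extension of $F_X$ cut out by $\cC$ has Galois group $\Hom(\cC/\cC_0,V)$, because $V$ is absolutely simple. Put $n=\lfloor\log\cL\rfloor$. By Chebotarev's theorem, we may choose at random a set $\Sigma$ of $n$ primes split in $F_X$, with embeddings, such that
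\begin{equation}\label{rand}
\text{the maps $\loc_\ell$, $\ell\in\Sigma$, are independent and uniform in $\Hom(\cC/\cC_0,V)$.}
\end{equation}
We also choose a uniformly random ordering of the set of bases of $U$. These \emph{auxiliary data} are independent of $d$. If $d$ has a frame, we define $M(d)$ using the first one in the ordering.

\subsubsection{Passing to cubes}
Let $0\le j\le k$, and select $j$ of the cells in (B2). Subdivide them according to the Legendre symbols modulo the odd primes dividing $a$, and discard the pieces of relative size less than $\eta$. This discards a proportion $o(1)$ of the box. Take $q_i,q_i'$ in a common remaining piece of the $i$-th cell. We call the tuple $(q_i,q_i')_i$, and its field $L$, \emph{admissible} if $q_i\neq q_i'$ for all $i$ and
$$
\Big|\E_{p\in\cX}\prod_{i\in I}\Big(\frac{q_iq_i'}p\Big)\Big|\le\frac1{\log X}
$$
for every non-empty $I$ and every cell $\cX\subset P_1\cup P_2$ of the box.

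For admissible $L$, restrict the box as follows. Fix the primes $q_i$, and replace each cell in $P_1\cup P_2$ by its subset of primes split in $L$. A restricted cell of this kind at $y$ has at least $\eta^3y$ elements. Proposition \ref{mat} applies to any element of the restricted box which has a frame. Let $\E_L$ denote expectation over the restricted box and the auxiliary data. For $j=0$ the box is unchanged, and we write $\E$.

\begin{lem}\label{cube}
Let $j\geq1$. Let $\Phi$ be a function of $d$ and the auxiliary data, with $|\Phi|\le1$. Put $\Phi_L(d)=\prod_I\Phi(d_I)$, the factors with $|I|$ odd being conjugated. If $\E_L\Phi_L=o(1)$ for all admissible $L$, then $\E\,\Phi=o(1)$.
\end{lem}
\begin{proof}
Fix the $j$ pieces, and let the $q_i,q_i'$ be independent and uniform in them. A bilinear form in Jacobi symbols of odd integers up to $y$ and $z$, with bounded coefficients, is $O(yz\min(y,z)^{-1/32})$ \cite[Lem.~4]{HB}. As $C_0$ is large, Markov's inequality shows that the tuple is inadmissible with probability $O((\log X)^{-2k})$.

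Let $s\le\cL$ be the number of cells in $P_1\cup P_2$. Put $w_i=2^s$ if the $s$ corresponding prime factors of $d$ split in $\Q(\sqrt{q_iq_i'})$, and $w_i=0$ otherwise. By the above, $\E(w_1\cdots w_i)=1+o(1)$, and the inadmissible tuples contribute $o(1)$ to it.

The Legendre symbols at these $s$ primes divide the $i$-th piece into at most $2^s$ classes. So for any function $\Psi$ of $q_i$,
$$
|\E_{q_i}\Psi(q_i)|^2\le\E_{q_i,q_i'}\,w_i\,\Psi(q_i)\overline{\Psi(q_i')}.
$$
Apply this for $i=1,\dots,j$ in turn, each time after the Cauchy--Schwarz inequality in the other variables with weight $w_1\cdots w_{i-1}$. We obtain
$$
|\E\,\Phi|^{2^j}\le(1+o(1))\,\E(w_1\cdots w_j\Phi_L).
$$
Up to $o(1)$, the right side is a weighted average of the $\E_L\Phi_L$.
\end{proof}

\subsection{Independence of symbols}
Fix an admissible $L$, possibly $L=\Q$.

\subsubsection{Setup}
Put $A=\F_2[G]$ and $\eps_i=1+g_i$. Then $\eps_i^2=0$, the maximal ideal is $\fm=(\eps_1,\dots,\eps_j)$, and $\tp$ is the coefficient of $\eps=\eps_1\cdots\eps_j$ in the basis of monomials in the $\eps_i$.

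Let $W=V\otimes A$, so that $H^1(\Q,W)=H^1(L,V)$. The Galois action is through the full group $\GL(V)\times G$, since $L$ and $\Q(V)$ have disjoint ramification. Hence every non-zero Galois submodule of $W$ contains $\eps V$. The Weil pairing and the product in $A$ give $A$-valued local pairings on the cohomology of $W$, which satisfy reciprocity. At a place $v$ split in $L$, we have $H^1(\Q_v,W)=H^1(\Q_v,V)\otimes A$, and we extend \eqref{coord} linearly.

For a set of places $Z\supset S$, let $\bH(Z)\subset H^1(\Q,W)$ consist of the classes unramified outside $Z\cup P_0$. The classes of $\bH(S)$ killed by $\fm$ form the group $\bH_0$ of classes in $H^1(\Q,V)$ unramified outside $S$. By \eqref{strict}, no non-zero class of $\bH(S)$ is trivial on $S$. Poitou--Tate duality now has two consequences.

First, $\#\bH(S)=\prod_{v\in S}\#H^1(\Q_v,W)/\#H^0(\Q_v,W)=(\#\bH_0)^{2^j}$. An $A$-module with socle of dimension $h$ embeds in $A^h$, so $\bH(S)$ is free. In particular, the reduction $\bH(S)\to\bH_0$, which is multiplication by $\eps$, is surjective.

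Second, let $v\notin S$ be split in $L$, with Frobenius $\sigma$ on $V$. Evaluation at a generator of tame inertia is a surjection $\bH(S\cup\{v\})\to W^{\sigma}$. Choose an $A$-linear section $\kappa_v$, depending only on $v$ and $L$. For $b\in P_1$, we also write $\kappa_b$ for the class in the image of this section with $\ram_b=1$. We arrange the embeddings so that $\sigma$ is constant on each cell.

\subsubsection{Tables}
Let $Z$ be the union of $S$, $\Sigma$ and the prime factors of $d$ in $P_1\cup P_2$. The decomposition
\begin{equation}\label{dec}
\bH(Z)=\bH(S)\oplus\bigoplus_{v\in Z\setminus S}\operatorname{im}\kappa_v
\end{equation}
identifies $\bH(Z)$ with a free $A$-module independent of $d$. Choose a basis of each $H^1(\Q_v,V)$, depending only on $v$ and equal to $u_v,t_v$ for $v\in P_1$. The \emph{table} of $d$ records:
\begin{itemize}
\item the matrices of $\loc_v$ on $\bH(Z)$, for $v\in Z$;
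\item the Tate pairing and the Kummer images of all local quadratic twists, for $v\in Z$;
\item the Legendre symbols of $-1$ and of the other prime factors of $d$, modulo each $v\in P_2$ dividing $d$.
\end{itemize}
It determines the conditions $\cK_{d,v}$. Together with the auxiliary data, it thus determines $\Sel_2(E_d)$, the frame and $M^L\bmod2$, by linear algebra.

Each entry of the table depends on at most two prime factors of $d$. The only entries depending on two primes $b\ne b'$ of $T$ are $\fr_{b'}(\kappa_b)$ and $\fr_b(\kappa_{b'})$. By reciprocity, their sum is determined by the localisations of $\kappa_b$ and $\kappa_{b'}$ on $S$.

Write $\fr,\ram:\bH(Z)\to A^T$ for the coordinates at $T$. Let $\Alt_T(A)$ be the group of symmetric matrices with zero diagonal. An element $R\in\Alt_T(A)$ acts on tables by
$$
\fr\longmapsto\fr+R\circ\ram,
$$
leaving all other entries unchanged.

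\begin{lem}\label{bil}
Let $\cX,\cX'\subset P_1\cup P_2$ be restricted cells at $y<z$, with $z\ge y_2$. Let $\sigma$ be the Frobenius of $\cX'$, and $\phi:W/(\sigma-1)W\to\F_2$ a linear form. For $v\in\cX$, let $c_v\in\bH(S\cup\{v\})$ be such that $\phi$ is non-zero on the Galois submodule generated by the image of inertia at $v$ under $c_v$. Then for any $|\beta_w|\le1$,
$$
\E_{v\in\cX}\Big|\E_{w\in\cX'}\,\beta_w(-1)^{\phi(c_v(\Frob_w))}\Big|\ll(\log X)^Cy^{-c},
$$
where $C,c>0$ depend only on $k$.
\end{lem}
\begin{proof}
Let $K$ be the fixed field of $\sigma$ in $L(V)$. Then $\chi_v=(-1)^{\phi\circ c_v}$ is a quadratic Hecke character of $K$, and the sign in the statement is its value at a degree one prime $\mathfrak p_w\mid w$. By hypothesis $\chi_v$ is ramified above $v$, so these characters are distinct. The degree of $K$ is bounded. Its discriminant and the conductors of the $\chi_v$ are at most $z^{O(1)}$, with an exponent depending only on $k$ once $X$ is large.

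The convexity bound gives $\sum_{N\mathfrak n\le Y}\chi_v\chi_{v'}(\mathfrak n)\ll z^{O(1)}Y^{1-c'}$ for $v\neq v'$, with $c'>0$ depending only on the degree. For $v=v'$ the sum is $\ll Y(\log Y)^{O(1)}$. Take $Y=(2z)^h$, with $h$ large in terms of $k$. Bounding the row sums of the Gram matrix, we get
$$
\sum_{v\in\cX}\Big|\sum_{N\mathfrak n\le Y}\gamma_{\mathfrak n}\chi_v(\mathfrak n)\Big|^2\ll Y(\log X)^{O(1)}\sum_{\mathfrak n}|\gamma_{\mathfrak n}|^2 .
$$
Apply this to the $h$-th power of $\sum_w\beta_w\chi_v(\mathfrak p_w)$, for which $\sum|\gamma_{\mathfrak n}|^2\le h!\,|\cX'|^h$. The $2h$-th moment of the inner average is then $\ll(\log X)^{O(1)}/y$, and H\"older's inequality concludes.
\end{proof}

\begin{prop}\label{indep}
Let $\Phi$ be a function of the table and the auxiliary data, with $|\Phi|\le1$. Averaging $\Phi$ over a subgroup of $\Alt_T(A)$ changes $\E_L\Phi$ by $o(1)$.
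\end{prop}
\begin{proof}
It suffices to treat the whole group, since $\Phi$ and its partial average have the same full average.

Consider primes $b<b'$ from two cells of $T$, and condition on all the other primes and the auxiliary data. The table is determined by $\fr_{b'}(\kappa_b)\in A$, a function of $b$, and a function of $b'$. The last two take $\exp(O(\cL^2))$ values. A non-trivial character of $A$ is $x\mapsto(-1)^{\tp(\gamma x)}$ with $\gamma\ne0$. Lemma \ref{bil} applies to $c_b=\gamma\kappa_b$ and $\phi=\tp\circ\fr_{b'}$, since $\phi$ is non-zero on $\eps V$.

As $b>y_2$, the entry $\fr_{b'}(\kappa_b)$ is therefore uniform and independent of the two functions, up to an error $O(\exp(-(\log X)^{1/200}))$ in total variation. So we may average any bounded function over this entry at that cost. Repeat for each of the $O(\cL^2)$ pairs.
\end{proof}

\subsection{Classes trivial at the large primes}
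Put $L_1=\Q(\sqrt{q_1q_1'})$ if $j\ge1$, and $L_1=\Q$ if $j=0$.

\begin{prop}\label{nd}
With high probability in the restricted box, the following holds. A class in $H^1(L_1,V)$ which is unramified outside $S$ and the primes dividing $d$, and trivial above $T$, is either zero or the restriction of $\zeta$.
\end{prop}
\begin{proof}
In this proof, $A$, $W$, $\bH$ and $\kappa_v$ are formed with $L_1$ in place of $L$; Lemma \ref{bil} holds for them as well. By \eqref{dec}, a class as in the statement has the form
$$
c=h+\sum_v\kappa_v(x_v),\qquad h\in\bH(S),
$$
where $v$ runs over the prime factors of $d$ in $(P_1\cup P_2)\setminus T$. Call $(h,(x_v))$ its \emph{pattern}. By (B3), there are $O(2^{0.22\cL})$ patterns.

Fix a pattern other than those of $0$ and $\zeta$, and a cell $\cX'$ of $T$. We claim that, outside an event of probability $O((\log X)^{-2})$ for the primes not in $T$, at most a proportion $\frac12+o(1)$ of $b\in\cX'$ have $\loc_bc=0$. Granting this, we may assume it for all patterns and cells at once. The primes of $T$ are independent, so the proposition fails with probability at most
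$$
o(1)+O\big(2^{0.22\cL}(\tfrac12+o(1))^{0.24\cL}\big)=o(1).
$$

Suppose first that $x_v\ne0$ for some $v>y_0$. Fix the other primes outside $T$. By Markov's inequality, it suffices to show that
$$
\E_v\big|\E_b(-1)^{\tp(\fr_bc)}\big|\ll(\log X)^{-3}.
$$
If the cell of $v$ lies below $\cX'$, this is Lemma \ref{bil}, as $C_0$ is large. Otherwise we use reciprocity:
$$
\fr_b(\kappa_v(x_v))=\langle\kappa_v(x_v),\kappa_b\rangle_v+\sum_{s\in S}\langle\kappa_v(x_v),\kappa_b\rangle_s .
$$
The top coefficient of the first term is a non-zero linear form in $\kappa_b(\Frob_v)$. Divide the primes $v$ into boundedly many classes, on each of which this form and $\loc_S\kappa_v(x_v)$ are constant. The image of inertia at $b$ under $\kappa_b$ generates $W$. So Lemma \ref{bil} applies with the two cells interchanged, the absolute value being absorbed in the coefficients $\beta_v$.

Now suppose that $x_v=0$ for all $v>y_0$, and put $F=\Omega_SL$. By \eqref{S4} for $\Gal(F/L_1)$, the restriction $c:G_F\to W$ is non-zero. Let $N/F$ be the extension it cuts out. Its group is a submodule of $W$ containing $\eps V$, so it has non-zero image in $W/(\sigma-1)W$ for any transposition $\sigma$. Hence, among the elements of $\Gal(N/\Q)$ above the Frobenius class defining $\cX'$, at most half give $\loc_bc=0$.

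The field $N$ has bounded degree and $\log|\disc N|\ll\cL^2$. Since $\Gal(N/F)$ has trivial coinvariants, the quadratic subfields of $N$ lie in $F$, and have discriminant $(\log X)^{O(1)}$. By Stark \cite{St}, an exceptional zero of the zeta function of $N$ comes from such a subfield, so Siegel's theorem applies to it. The effective Chebotarev theorem \cite{LO} then counts the primes up to $z\in[y_2,2X]$ in any conjugacy class with error $O(z(\log X)^{-100})$. This proves the claim.
\end{proof}

\section{Proofs of main results}\label{s:pf}
Both Theorem \ref{ThmA} and Theorem \ref{ThmB} are deduced from Theorem \ref{dist}.

\subsection{Distribution of Selmer groups}\label{ss:dist}
For $d=d_\xi m\in\cD_\xi$, the root number of $E_d$ is
\begin{equation}\label{root}
w_\xi=-\Big(\frac{-1}m\Big)\prod_{p\in S\setminus\{\infty\}}w_p(E_d),
\end{equation}
which depends only on $\xi$. Since $E_d(\Q)[2]=0$, the theorems of Cassels \cite{Ca} and Monsky \cite{Mo} give
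\begin{equation}\label{par}
(-1)^{\dim\Sel_2(E_d)}=(-1)^{\corank\Sel_{2^\infty}(E_d)}=w_\xi .
\end{equation}
Put
$$
\alpha(s)=\prod_{i\ge1}(1+2^{-i})^{-1}\prod_{i=1}^s\frac2{2^i-1}.
$$
This is the limiting probability that a large alternating matrix over $\F_2$, of size congruent to $s$ modulo $2$, has kernel of dimension $s$. The $\alpha(s)$ sum to $1$ over each parity (cf.~\cite{PR}, \cite{BKLPR}).

\begin{thm}\label{dist}
Let $r\ge1$ satisfy $(-1)^r=w_\xi$.
\begin{itemize}
\item[(1)] The set of $d\in\cD_\xi$ with $\dim\Sel_2(E_d)=r$ has density $\alpha(r-1)$ in $\cD_\xi$.
\item[(2)] Let $m\geq1$, and let $M$ be Haar-random among the alternating $r\times r$ matrices with entries in $2\Z_2$. On the set in (1), the dimension of $J_m(d)$ and the event $\zeta\in J_m(d)$ have the same joint distribution as the dimension of $J_m(M)$ and the event $(1,0,\dots,0)\in J_m(M)$.
\end{itemize}
\end{thm}
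\begin{proof}
Take $k=m+1$. By Lemma \ref{box}, it suffices to prove both assertions up to $o(1)$ in a typical box, and then let $B\to\infty$. In Steps 1 and 2 we work in the restricted box of any admissible $L$, and assume the conclusion of Proposition \ref{nd}.

\smallskip
\emph{Step 1: the $2$-Selmer group.}
Let $\Sel^T\subset H^1(\Q,V)$ be the group of classes satisfying the Kummer conditions outside $T$. By Poitou--Tate duality, its image under $(\fr,\ram)$ is a Lagrangian subspace of $\F_2^T\oplus\F_2^T$. By Proposition \ref{nd}, the kernel is $\langle\zeta\rangle$. Put
$$
\Pi=\ram(\Sel^T),\qquad N=\Sel^T\cap\ker(\ram).
$$
Then $\fr$ identifies $N/\langle\zeta\rangle$ with $\Pi^\perp$. By (B3), we have $\dim N\le0.11\cL+O(1)$, and so $\dim\Pi\ge0.13\cL-O(1)$.

The formula $\psi(\ram y,\ram y')=\fr(y)\cdot\ram(y')$ defines a bilinear form on $\Pi$. It is alternating, by reciprocity for the quadratic forms. Since $\Sel_2(E_d)$ is the kernel of $\fr$ on $\Sel^T$, we obtain
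\begin{equation}\label{ker}
\ram:\Sel_2(E_d)/\langle\zeta\rangle\xrightarrow{\ \sim\ }\ker\psi .
\end{equation}
Translating the table by $R\in\Alt_T(A)$ does not change $\Sel^T$, $\Pi$, $N$ or $\fr|_N$, and it adds to $\psi$ the restriction of $R\bmod\fm$ to $\Pi$. For uniform $R$, the form $\psi$ thus becomes uniform. Assertion (1) follows from Proposition \ref{indep} and \eqref{par}.

We shall need one more fact. For uniform $R$ and $c\in\Sel^T\setminus N$,
\begin{equation}\label{sym}
\text{the probability that $c\in\Sel_2$ and $\dim\Sel_2=r$ does not depend on $c$,}
\end{equation}
where $\Sel_2$ is computed from the translated table. Indeed, the probability that $\ram(c)\in\ker\psi$ and $\dim\ker\psi=r-1$ is independent of $c$, by $\GL(\Pi)$-invariance. Given such a $\psi$, the vector $\fr(c)$ is uniform in $\Pi^\perp$.

\smallskip
\emph{Step 2: the auxiliary primes.}
By \eqref{ker} and Lemma \ref{vis}, we have $\Sel_2(E_d)\cap\cC_0=0$. So if $\dim\Sel_2(E_d)=r$, then \eqref{rand} shows that a frame exists with probability at least $1-2^r4^{-n}=1-o(1)$.

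Suppose that $j\ge1$, and put $W_1=V\otimes\F_2[\eps_1]$. Choose a lift of $\zeta$ to $\bH(S)$ depending only on $L$, and let $\tilde\zeta$ be its image in $H^1(\Q,W_1)$. Write $\loc_v\tilde\zeta=\loc_v\zeta+\eps_1z_v$ for $v\in Z$, and define a linear form on $\Sel^T$ by
$$
\lambda(y)=\sum_{v\in Z\setminus\Sigma}\langle y,z_v\rangle_v .
$$
It does not depend on $\Sigma$. It is unchanged by translation of the table, as $z_b$ is unramified for $b\in T$.

The lifts of $\zeta$ to $H^1(\Q,W_1)$ are the classes $\tilde\zeta+\eps_1y$ with $y\in H^1(\Q,V)$. By Poitou--Tate duality, $\lambda=0$ exactly when some lift is trivial on $T$ and satisfies the Kummer conditions elsewhere. The restriction of $\zeta$ to $L_1$ corresponds to $\eps_1\zeta$, which is not a lift. So Proposition \ref{nd} gives $\lambda\neq0$.

By \eqref{rand}, the probability that $\lambda$ factors through $\loc_\Sigma$ is then at most $4^n\#\cC_0/\#\Sel^T=o(1)$. If it does not, reciprocity shows that
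\begin{equation}\label{star}
\text{no lift of $\zeta$ to $H^1(\Q,W_1)$ is trivial on $T$ and satisfies the Kummer conditions outside $T\cup\Sigma$.}
\end{equation}
Thus \eqref{star} holds with high probability.

\smallskip
\emph{Step 3: Weyl sums.}
By Proposition \ref{mat}(2), the matrix $M(d)$ is alternating modulo $2^{k-1}=2^m$. For (2), it therefore suffices to show that its entries above the diagonal are jointly equidistributed in $2\Z/2^k\Z$.

Let $1\le j\le k-1$, and let $(\tau_{il})_{i<l\le r}$ be integers, not all even. Put
$$
\Phi(d)=\exp\Big(\frac{2\pi\sqrt{-1}}{2^{j+1}}\sum_{i<l}\tau_{il}M(d)_{il}\Big)
$$
if $\dim\Sel_2(E_d)=r$ and $d$ has a frame, and $\Phi(d)=0$ otherwise. We have to show that $\E\,\Phi=o(1)$. By Lemma \ref{cube}, it is enough that $\E_L\Phi_L=o(1)$ for admissible $L$ of degree $2^j$.

By Proposition \ref{mat}(3), whenever $\Phi(d)\neq0$ we have
$$
\Phi_L(d)=(-1)^{\Theta},\qquad\Theta=\sum_{i<l}\tau_{il}\tp(M^L_{il}).
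$$
This depends only on $M^L\bmod2$, and so on the table and the auxiliary data. We extend it to translated tables by the same linear algebra, with value $0$ if the classes $y_i$ are not defined. From now on $y_i$, $M^L$, $H$ and $H'$ are reduced modulo $2$.

We first compute the effect of translating by $\theta R$, where $\theta\in\fm$ and $R\in\Alt_T(\F_2)$. Note that $\theta^2=0$, and that the $2$-Selmer group and the frame do not change. Let $Y\subset\bH(Z)$ be cut out by the Kummer conditions outside $T\cup\Sigma$. The map
$$
(\loc_\Sigma,\fr):Y\longrightarrow\big((H/H')\otimes A\big)\oplus A^T
$$
is injective by Proposition \ref{mat}(1), and so bijective by Poitou--Tate duality. Translation alters it by a multiple of $\theta$. Hence it stays bijective, and the new classes $y_i'\in Y$ satisfy $\theta y_i'=\theta y_i$. In the original coordinates we have $\fr(y_i')=\theta R\ram(y_i)$ and $\fr(y_l)=0$. Reciprocity for $y_i'$ and $y_l$ now shows that $M^L_{il}$ changes by
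\begin{equation}\label{var}
\theta\,\ram(y_l)^{t}\,R\,\ram(y_i).
\end{equation}
Thus $\Theta$ changes by a linear form in $R$. If this form is non-zero, the average of $\Phi_L$ over $\theta\Alt_T(\F_2)$ vanishes.

\smallskip
\emph{Case (a): $\tau_{il}$ is odd for some $1<i<l$.}
Take $\theta=\eps$. As $y_i$ reduces to $c_i$ modulo $\fm$, the linear form is $\sum_{1<i<l}\tau_{il}\ram(c_l)^tR\ram(c_i)$. It is non-zero, since $\ram(c_2),\dots,\ram(c_r)$ are independent by \eqref{ker}. Proposition \ref{indep} gives $\E_L\Phi_L=o(1)$.

\smallskip
In the remaining cases only the $\tau_{1l}$ can be odd. Put $c=\sum_{l>1}\tau_{1l}c_l\in\Sel_2(E_d)\setminus\langle\zeta\rangle$.

\smallskip
\emph{Case (b): $j\ge2$.}
Take $\theta=\eps_2\cdots\eps_j$. Since $\ram(\zeta)=0$, we have $\ram(y_1)\equiv\eps_1x$ modulo $(\eps_2,\dots,\eps_j)$ for some $x\in\F_2^T$. By \eqref{var}, the linear form is $\ram(c)^tRx$.

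If $x=\ram(c')$ with $c'\in\{0,c\}$, then adding $\eps_1c'$ to the image of $y_1$ in $H^1(\Q,W_1)$ gives a lift excluded by \eqref{star}. So with high probability $x$ and $\ram(c)$ are independent, and the form is non-zero. We conclude as in (a).

\smallskip
\emph{Case (c): $j=1$.}
Put $y=\sum_{l>1}\tau_{1l}y_l$, so that $\Theta=\tp\langle y,e_1\rangle_\Sigma$. The classes $c$ and $z_\ell$ are unramified at $\ell\in\Sigma$, so we may replace $e_1$ by $\loc_\Sigma\tilde\zeta$. Outside $\Sigma$, both $y$ and $\zeta$ satisfy the Kummer conditions. Reciprocity therefore gives
$$
\Theta=\tp\sum_{v\in Z\setminus\Sigma}\langle y,\loc_v\zeta+\eps_1z_v\rangle_v=\lambda(c).
$$
As the ordering of the bases varies, $c$ is uniform in $\Sel_2(E_d)\setminus\langle\zeta\rangle$. By Step 2, $\E_L\Phi_L$ is thus, up to $o(1)$, the expectation of
$$
\frac{\mathbf 1_{\dim\Sel_2=r}}{2^r-2}\sum_{c\in\Sel_2\setminus\langle\zeta\rangle}(-1)^{\lambda(c)} .
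$$
By Proposition \ref{indep}, we may first average this over $\Alt_T(A)$. By \eqref{sym}, the result is at most the absolute value of the mean of $(-1)^\lambda$ on $\Sel^T\setminus N$. Since $\lambda\ne0$, that is at most $1/(\#\Pi-1)=o(1)$.
\end{proof}

\begin{remark}
For $j=1$, the quantity $\Theta$ measures the change of the Cassels--Tate pairing under a single twist. Formulas of the kind used in Case (c) are due to Smith and Morgan (cf.~\cite{Mor}).
\end{remark}

\subsection{The Hasse principle}\label{ss:hp}
Put $J_\infty(d)=\bigcap_mJ_m(d)$. As $E_d(\Q)[2]=0$, this is the $2$-torsion of the maximal divisible subgroup of $\Sel_{2^\infty}(E_d)$. Its dimension is the corank. Since $E_d(\Q)\otimes\Q_2/\Z_2$ is divisible, $C_d$ survives all descents if and only if $\zeta\in J_\infty(d)$.

\vskip2mm
{\it Proof of Theorem \ref{ThmA}}.
Fix $\xi$, and let $r$ and $M$ be as in Theorem \ref{dist}. Almost surely, the kernel of $M$ on $\Z_2^r$ has rank $0$ for even $r$ and rank $1$ for odd $r$, and $J_m(M)$ equals its reduction for all large $m$. For odd $r$, this line is uniformly distributed in $\F_2^r$, by $\GL_r(\Z_2)$-invariance.

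By \eqref{par}, we have $J_\infty(d)=J_m(d)$ whenever $J_m(d)$ is zero, or is a line and $r$ is odd. Apply Theorem \ref{dist}(2) and let $m\to\infty$. Among the $d\in\cD_\xi$ with $\dim\Sel_2(E_d)=r$, we find that $100\%$ have corank at most one. If $r$ is odd, a proportion $1/(2^r-1)$ have $\zeta\in J_\infty(d)$.

The densities $\alpha(r-1)$ add up to $1$, so we may sum over $r$. If $w_\xi=+1$, then $J_\infty(d)=0$ for $100\%$ of $d\in\cD_\xi$, and $C_d(\Q)=\emptyset$ for these $d$ because $\zeta\neq0$. If $w_\xi=-1$, the corank is one for $100\%$ of $d\in\cD_\xi$, and the density of those surviving all descents is
$$
\sum_{r\text{ odd}}\frac{\alpha(r-1)}{2^r-1}=\frac12\sum_{r\text{ odd}}\alpha(r)=\frac12 .
$$
Each of $\cD^\pm$ is a finite union of sets $\cD_\xi$, which proves (1) and (2).

If $f$ has a real root, then $C_d(\mathbb R)\ne\emptyset$ for either sign of $d$. Changing the component of $\xi$ at $\infty$ is thus an involution on the soluble classes. It preserves $|d_\xi|$ and the local root numbers in \eqref{root}, and changes the sign of $(\frac{-1}m)$. Now (3) follows from \eqref{count}. \qed

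\vskip2mm
{\it Proof of Theorem \ref{ThmB}}.
By Theorem \ref{ThmA}(2) and \eqref{cv}, the group $\Sha(E_d)$ is finite for $100\%$ of $d\in\cD^-$. For these $d$, the curve $C_d$ survives all descents exactly when it has a rational point. Both assertions now follow from Theorem \ref{ThmA}. \qed

\begin{remark}
\begin{itemize}
\item[(i)] The condition on $\disc f$ enters only through Lemma \ref{vis}. It may be replaced by the condition that $f$ has no root in $\Q(E[2^\infty])$.
\item[(ii)] The proof uses both $3$-cycles and transpositions in the Galois group. It does not cover proper subgroups of $S_4$, and in particular not the quartics of \cite{BM}.
\end{itemize}
\end{remark}

\end{document}
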